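# Strict comparison and pure infiniteness for minimal actions of exact groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a countable exact group act minimally on an infinite compact metrizable space of finite dimension. If the action is topologically free, we prove that the reduced crossed product is either stably finite or purely infinite. If the action is free and has an invariant measure, the crossed product has strict comparison and stable rank one, and it has real rank zero when the space is a Cantor set. We assume neither amenability of the action nor dynamical comparison. The results hold for twisted étale groupoids whose fibres have property A.

## 1. Introduction

Matsumoto [Mat] gave sufficient conditions for a $C^*$-symbolic crossed product to be simple and purely infinite, and studied real rank zero for related stably finite algebras. For commutative coefficients, these are algebras of étale groupoids. The underlying problem is therefore a general one: to what extent do invariant measures determine the comparison theory of the $C^*$-algebra of a minimal dynamical system? In particular, does the absence of invariant measures force pure infiniteness? A general simple nuclear $C^*$-algebra can be neither stably finite nor purely infinite [Rø].

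### Previous results

The known general results pass through *dynamical comparison*, or a related regularity property of the type semigroup. Dynamical comparison asks that a set which is smaller than another in every invariant measure can be cut up and moved inside it.

* Rørdam and Sierakowski [RS] treated Cantor actions of exact groups, assuming that the type semigroup is almost unperforated. Kwaśniewski, Meyer and Prasad [KMP] proved a conditional dichotomy of this kind for twisted groupoids.
* Gardella, Geffen, Kranz and Naryshkin [GGKN] proved dynamical comparison for amenable minimal actions of many nonamenable groups, in every dimension.
* Glasner and Liu [GL] proved it for zero-dimensional actions of amenable groups. They deduced $\mathcal Z$-stability for free minimal actions of these groups in finite dimension. Elek and Timár [ET] (in the principal case) and Liu, Ma and Wu [LMW] proved comparison for minimal amenable groupoids with zero-dimensional unit space.

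For nonamenable actions this route is closed. Boldrini and Prasad [BP] found topologically free minimal Cantor actions of the exact group $F_\infty$ without dynamical comparison, both with and without invariant measures.

Regularity of nonnuclear crossed products was known for special or generic actions. Bell, Geffen and Kerr [BGK] proved that stable rank one is generic in certain classes of Cantor actions of free groups. Bell [Be] proved selflessness for certain Cantor actions. The paper [BP] gives examples with strict comparison but without dynamical comparison.

### Results

Throughout, $G$ is a minimal, second countable, locally compact Hausdorff étale groupoid. Its unit space $X$ is compact, infinite and of finite covering dimension. We fix a twist $\Sigma$ and put $A=C^*_r(G,\Sigma)$. We write $G_x=s^{-1}(x)$.

**Definition.** $G$ has *property A* if for every compact $K\subset G$ and $\varepsilon>0$ there is $N$ with the following property. For every $x\in X$ there are functions $\varphi_i:G_x\to[0,1]$, each supported on at most $N$ points, such that
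$$\sum_i\varphi_i^2=1,\qquad \sum_i|\varphi_i(\gamma)-\varphi_i(\zeta)|^2\le\varepsilon\quad\text{whenever }\gamma\zeta^{-1}\in K .$$

No continuity or measurability in $x$ is required. Every action of a countable exact group has this property, because exactness is equivalent to Yu's property A [Oz]. So does every amenable groupoid: if $g\in C_c(G)$ is an approximately invariant probability density on the range fibres, take $\varphi_\zeta(\gamma)=g(\gamma\zeta^{-1})^{1/2}$ for $\zeta\in G_x$.

Let $M$ be the set of invariant probability measures on $X$, and let $\mathbb E:A\to C(X)$ be the canonical expectation. For $\mu\in M$ put $\tau_\mu=\mu\circ\mathbb E$ and $d_\mu(a)=\lim_k\tau_\mu(a^{1/k})$. Cuntz subequivalence is written $\precsim$. For open $U\subset X$, let $g_U\in C(X)_+$ satisfy $\{g_U>0\}=U$.

We call $G$ *topologically principal* if the points with trivial isotropy are dense. We call it *essentially free* if they have full measure for every $\mu\in M$.

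**Main Theorem.** *Suppose that $G$ has property A.*

1. *Let $F\subset X$ be compact and $U\subset X$ nonempty and open, with $\mu(F)<\mu(U)$ for all $\mu\in M$. Then $g_O\precsim g_U$ for some open $O\supset F$.*
2. *If $G$ is topologically principal, then the simple algebra $A$ is stably finite when $M\neq\emptyset$ and purely infinite when $M=\emptyset$.*
3. *If $G$ is essentially free and $M\ne\emptyset$, then $A$ has strict comparison: for positive matrices $a,b$ over $A$,*
$$d_\mu(a)<d_\mu(b)\ \text{ for all }\mu\in M\quad\Longrightarrow\quad a\precsim b .$$
*Moreover, $\mathrm{Cu}(A)$ is almost unperforated and almost divisible, and $A$ has stable rank one. If $\dim X=0$, then $A$ has real rank zero.*

**Corollary A.** *Let a countable exact group $\Gamma$ act minimally and topologically freely on an infinite compact metrizable space $X$ of finite dimension. If there is no invariant probability measure, then $C(X)\rtimes_r\Gamma$ is purely infinite. If there is one and the action is free, then $C(X)\rtimes_r\Gamma$ has strict comparison and stable rank one, and it has real rank zero when $X$ is a Cantor set.*

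In particular, amenable minimal topologically free actions of nonamenable groups on finite-dimensional spaces give Kirchberg algebras. This settles [STW, Problem XXXII(2)] in finite dimension. Dimension zero is due to [ET, LMW].

**Corollary B.** *A unital simple separable nuclear $C^*$-algebra with a Cartan subalgebra whose spectrum is finite-dimensional is either stably finite or a UCT Kirchberg algebra. If the Cartan subalgebra is a $C^*$-diagonal, the algebra has strict comparison.*

Indeed, such an algebra is $C_r^*(G,\Sigma)$ with $G$ minimal and topologically principal, and $G$ is principal in the case of a diagonal [Re]. The groupoid is amenable [Ta], and the UCT holds [BL]. A finite spectrum gives a matrix algebra.

Some restriction on the dimension is necessary. In infinite dimension, the dichotomy can fail for amenable groupoids [KM], and strict comparison can fail for minimal homeomorphisms [GK]. We do not settle the conjecture of [GGKN] on dynamical comparison, and we do not know whether property A can be omitted.

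### Method

We replace injective maps by operators that are bounded below. Property A lets us test a lower bound on finite sets of a fixed size $N$. The argument has two new ingredients, and in both the range of the operator is fixed before $N$ is chosen.

* Proposition 4.2 thins a bipartite graph until it has no small dense pieces. Its normalized incidence operator is then bounded below, although the graph need not contain a continuous matching.
* Proposition 6.2 is a continuous version of the restricted invertibility theorem of Bourgain and Tzafriri. It holds for all invariant measures simultaneously, and it reduces comparison of positive elements to comparison of sets.

From now on $G$ has property A.

## 2. Preliminaries

We regard $\Sigma$ as a line bundle. Each $b\in A$ has continuous coefficients $b(\gamma)$. The regular representation $\lambda_x$ on $\ell^2(G_x)$ has matrix entries $b(\gamma\zeta^{-1})$, once unit vectors are chosen in the lines. Right multiplication by $\gamma\in G_x$ identifies $G_{r(\gamma)}$ with $G_x$, and it intertwines the two representations up to a diagonal unitary.

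For $V\subset X$ put $V[x]=G_x\cap r^{-1}(V)$. The compression of an operator $h$ to $\ell^2(W)$ is written $h_W$.

By minimality, $X$ has no isolated points, all orbits are infinite, and each $\mu\in M$ is atomless with full support. The set $M$ is compact. We often use *Dini's argument*: if an upward directed family of continuous functions on $M$ has a strictly positive supremum at each point, then some member is strictly positive. In particular, a compact set that is null for all $\mu\in M$ has neighbourhoods of uniformly small measure.

### Localization

An operator $h$ has *propagation in $K$* if $h(\gamma,\zeta)=0$ unless $\gamma\zeta^{-1}\in K$. For symmetric $K$, a set is *$K$-connected* if it is connected for this adjacency relation. The following is a standard form of operator norm localization; compare [CTWY].

**Lemma 2.1.** *Given a compact symmetric $K\subset G$ and $C,\varepsilon>0$, there is $N$ with the following property. Let $S\subset G_x$, and let $h$ be self-adjoint on $\ell^2(S)$, with propagation in $K$ and entries bounded by $C$. If $h_W\ge t$ for all $K$-connected $W\subset S$ with $|W|\le N$, then $h\ge t-\varepsilon$.*

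*Proof.* Take $N$ and $(\varphi_i)$ from the definition of property A. The compression of $h$ to $S\cap\operatorname{supp}\varphi_i$ is a direct sum over $K$-components. Hence $\sum_i\varphi_ih\varphi_i\ge t$. The operator $h-\sum_i\varphi_ih\varphi_i$ has entries
$$\tfrac12 h(\gamma,\zeta)\sum_i(\varphi_i(\gamma)-\varphi_i(\zeta))^2 .$$
The number of nonzero entries in any row or column is bounded in terms of $K$. So its norm is at most $\varepsilon$ if the tolerance in the definition is small enough. ∎

By approximation, the conclusion also holds for the compressions of any family $(h_x)_x$ that is a uniform limit of families as in the lemma. Then $K$ and $N$ depend on the family and on $\varepsilon$, but not on $x$ or $S$.

### Invariant zero-dimensional sets

The next lemma is a general position argument of the kind used to prove the small boundary property; compare [Sz].

**Lemma 2.2.** *Let $n=\dim X$. Then $X=Z_0\cup\dots\cup Z_n$, where each $Z_i$ is an invariant Borel set of dimension at most zero and $\mu(Z_i)=1$ for all $\mu\in M$.*

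*Proof.* We claim that a generic sequence $(f_j)\in C(X,\mathbb R)^{\mathbb N}$ has the following property: for each orbit there are at most $n$ pairs $(j,x)$ with $x$ in the orbit and $f_j(x)=0$.

Consider distinct pairs $(j_0,x_0),\dots,(j_n,x_n)$ with all $x_a$ in one orbit. There are a compact neighbourhood $C$ of $x_0$ and embeddings $\theta_a:C\to X$, given by bisections, with $\theta_a(x_0)=x_a$. We can arrange that $\theta_a(C)\cap\theta_b(C)=\emptyset$ whenever $a\neq b$ and $j_a=j_b$. By second countability, countably many such data cover all tuples.

Since $\dim C\le n$, the maps $C\to\mathbb R^{n+1}$ that omit $0$ form an open dense set [HW, Chapter VI]. By disjointness and Tietze's theorem, the functions $f_{j_a}\circ\theta_a$ can be perturbed independently. So the condition that they have no common zero is open and dense. Baire's theorem proves the claim.

Generically, each family $\{f_j:j\equiv i \bmod (n+1)\}$ is also dense in $C(X,\mathbb R)$. Let $Z_i$ be the union of the orbits containing no zero of a function in the $i$th family. These Borel sets cover $X$. The sets $\{f_j>0\}\cap Z_i$ with $j\equiv i$ form a clopen basis of $Z_i$.

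Finally, $F=\{f_j=0\}$ meets each orbit $[x]$ in at most $n$ points. Invariance of $\mu$ gives
$$\int_F|[x]|\,d\mu(x)=\int|[x]\cap F|\,d\mu(x)\le n .$$
Orbits are infinite, so $F$ and its saturation are null. ∎

Let $Z$ be one of these sets, and assume it is nonempty. A *clopen* subset of $Z$ always means a relatively clopen one. Both $Z$ and $G_Z=s^{-1}(Z)$ are separable, metrizable and zero-dimensional. Thus their finite open covers are refined by finite clopen partitions, and finitely valued continuous functions are dense in $C_b(Z)$.

Call $E\subset G_Z$ *tame* if it is clopen in $G_Z$ and relatively compact in $G$. Tame sets are closed under finite unions, differences, inverses, products, sources and ranges. To see that products and images are closed, pass to convergent subsequences in $G$ and use the invariance of $Z$. Every tame set is a finite disjoint union of tame bisections.

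Consequently, the following are clopen conditions on $x\in Z$: a given word in tame bisections is defined at $x$; two such words give the same arrow at $x$; such a word sends $x$ into a given clopen set. The sets constructed in Section 4 are defined by finitely many tests of this form.

Consider the convolution algebra of bounded continuous sections over $G_Z$ that vanish outside a compact subset of $G$. Let $A_Z$ be its completion in the norm $\sup_{x\in Z}\|\lambda_x(\cdot)\|$. It contains $C_b(Z)$. Restriction gives a unital homomorphism $A\to A_Z$, which we suppress from the notation.

By partitions of unity, the elements $t1_C$, with $t\in A$ and $C\subset Z$ clopen, span a dense subspace of $A_Z$. Elements of $A_Z$ have continuous coefficients on $G_Z$. The expectation $\mathbb E:A_Z\to C_b(Z)$ and the traces $\tau_\mu$ are defined as for $A$. Since $\mu(Z)=1$, these traces extend those on $A$.

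## 3. From $Z$ to a neighbourhood

**Lemma 3.1.** *Let $b\in A_+$ and let $V\subset Z$ be clopen.*

(a) *If $1_V\precsim b$ in $A_Z$, then $g_O\precsim b$ in $A$ for some open $O\supset V$.*

(b) *If $1_Vb1_V\ge c1_V$ with $c>0$, then there is an open $O\supset V$ such that $fbf\ge\frac c2f^2$ for all $f\in C_0(O)_+$.*

*Proof.* In both cases there are a clopen partition $V=V_1\sqcup\dots\sqcup V_k$, elements $t_i\in A$ and $c>0$ such that $t=\sum t_i1_{V_i}$ satisfies $t^*bt\ge c1_V$. In (a) this follows by approximation. In (b) take $k=1$ and $t_1=1$.

Put $V_0=Z\setminus V$. For $0\le i\le k$, the open sets
$$O_i=\{x\in X:\operatorname{dist}(x,V_i)<\operatorname{dist}(x,Z\setminus V_i)\}$$
are disjoint and satisfy $O_i\cap Z=V_i$. Let $O'=O_1\cup\dots\cup O_k$. For $x\in X$ define
$$h_x=\sum_{i,j\ge1}1_{O_i[x]}\,\lambda_x(t_i^*bt_j)\,1_{O_j[x]} .$$
Choose $K\supset X$ and $N$ by localization for this family, with error $c/4$.

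Call $y\in O'$ *good* if $(h_y)_W\ge 3c/4$ for every $K$-connected $W\subset O'[y]$ that contains the unit $y$ and has at most $N$ elements. Let $O$ be the interior of the set of good points.

We show that $V\subset O$. Let $x\in V$, and choose disjoint open bisections $B_l$ through the finitely many points of $K^N\cap G_x$. For $y$ near $x$, compactness gives $K^N\cap G_y\subset\bigcup_l B_ly$. Also $r(B_ly)$ lies in the same $O_i$ as $r(B_lx)\in Z$. After trivializing the twist on the $B_l$, the matrix of $h_y$ on the points $B_ly$ tends to that of $h_x$ as $y\to x$. Since $h_x\ge c$ on $\ell^2(O'[x])$, all $y$ near $x$ are good.

By right translation and localization, $h_x\ge c/2$ on $\ell^2(O[x])$ for every $x\in X$. For $f\in C_0(O)_+$, each $f1_{O_i}$ is continuous. So $t_f=\sum_{i\geq 1} t_if1_{O_i}$ belongs to $A$, and $t_f^*bt_f\ge\frac c2f^2$. This proves both assertions. ∎

## 4. Thinning a bipartite graph

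### Balancing

Let $P,Q\subset Z$ be clopen, viewed as the two sides of a bipartite graph. Let $E$ be a tame set with $s(E)=P$ and $r(E)\subset Q$. Call the points of $Q$ *bins*, and give them nonnegative integer capacities by a bounded continuous function.

A *choice* is a tame subset of $E$ containing exactly one arrow from each $p\in P$. Write $\pi(p)$ for the range of that arrow. A bin is *overfull* or *underfull* if the number of chosen arrows into it is above or below its capacity. Draw an arc $q\to q'$ if some $p$ with $\pi(p)=q$ has an arrow of $E$ to $q'$.

The next lemma is the shortest augmenting path method; compare [EL, GL]. It needs no freeness assumption.

**Lemma 4.1.** *For every $L$ there is a choice with no directed path of length at most $L$ from an overfull bin to an underfull bin.*

*Proof.* Partition $E$ into finitely many tame bisections, and start with the first available arrow at each point. Suppose that there is no such path of length less than $k$, where $k\ge1$. We remove those of length $k$.

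Let $\delta(q)$ be the minimum of $k$ and the directed distance from $q$ to the underfull bins. This is a continuous function, and we keep it fixed. An *improving path* consists of bins $q_0,\dots,q_k$, points $p_i$ with $\pi(p_i)=q_{i-1}$, and arrows $e_i:p_i\to q_i$ in $E$, such that $q_0$ is overfull, $q_k$ is underfull and $\delta(q_i)=k-i$. Its *type* lists the bisections containing the $e_i$ and the chosen arrows at the $p_i$.

If two improving paths share a bin or a point of $P$, then $\delta$ forces them to share it in the same position. If they also have the same type, they coincide.

Treat the finitely many types in turn. Along all currently improving paths of the given type, switch the choice at each $p_i$ to $e_i$. This gives a tame choice, and it creates no new overfull or underfull bins.

Initially $\delta(q')\ge\delta(\pi(p))-1$ for each arrow $p\to q'$. Switching $p$ lowers $\delta(\pi(p))$ by one, so afterwards $\delta(q')\ge\delta(\pi(p))$ for all arrows from $p$. At the end, a path of length at most $k$ from an overfull to an underfull bin must lower $\delta$ at every step. It therefore uses only points that were never switched. It was then improving throughout, and it would have been switched when its type was treated. So no such path remains. ∎

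### Thinning

**Proposition 4.2.** *Let $m\ge1$ and $d(m)=(64m^4)^m$. Let $V,U\subset Z$ be clopen, and let $E$ be a tame set of arrows from $V$ to $U$. Suppose that each point of $V$ emits at least $d(m)$ arrows of $E$, and that each point of $U$ receives at most $m$. Then $1_V\precsim1_U$ in $A_Z$.*

*Proof.* Put $c=1/(64m^4)$. Take $N$ from Lemma 2.1 for $K=\overline{E^{-1}E}$, $C=1$ and $\varepsilon=1/4$.

A subset $E'\subset E$ defines a bipartite graph between $V[x]$ and $U[x]$ for each $x\in Z$: join $\gamma$ to $\zeta$ if $\zeta\gamma^{-1}\in E'$. Functions on $Z$ are pulled back to these graphs by $r$.

We construct tame sets $E=E_m\supset\dots\supset E_1$ and clopen sets $U=Y_m\supset\dots\supset Y_1$ such that:

* each $x\in V$ emits $\deg_j(x)\ge c^{-j}$ arrows of $E_j$;
* each $y\in Y_j$ receives at most $j$ arrows of $E_j$.

**Step 1: dense sets.** Suppose $E_j$ and $Y_j$ are given, with $j\ge2$. Put $q=\lceil c\deg_j\rceil$, so that $q\le2c\deg_j$.

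Call a nonempty finite $W\subset V[x]$ *$j$-dense* if every $\gamma\in W$ has at least $2q(\gamma)$ neighbours in $Y_j[x]$ that are also adjacent to another member of $W$. Adjacency here refers to $E_j$.

Let $S_j$ be the set of $x\in V$ such that the unit $x$ belongs to a $j$-dense set with at most $N$ elements. The components of a dense set, for the relation of having a common neighbour, are dense. So membership in $S_j$ is tested within bounded distance of $x$, and $S_j$ is clopen. By right translation, every $j$-dense $W\subset V[x]$ with $|W|\le N$ lies in $S_j[x]$.

Let $Y_{j-1}$ consist of the points of $Y_j$ that receive at least two arrows of $E_j$ from $S_j$.

**Step 2: rejecting arrows.** Each $y\in Y_{j-1}$ will *reject* one of its arrows from $S_j$. For $x\in S_j$, let $w(x)$ be the number of unrejected arrows of $E_j$ from $x$ into $Y_{j-1}$. We claim that the rejections can be chosen tamely so that $w\ge q$ on $S_j$.

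Apply Lemma 4.1 to the inverse arrows, with $P=Y_{j-1}$, $Q=S_j$ and $L=N$. The capacity of $x$ is its number of arrows into $Y_{j-1}$, minus $q(x)$. Thus overfull means $w<q$, and underfull means $w>q$.

Suppose that $x$ is overfull. Take a $j$-dense $W\ni x$ with $|W|\le N$, and lift the rejections to the graph over $x$. For $\gamma,\gamma'\in W$ write $\gamma\to\gamma'$ if a common neighbour rejects $\gamma$. Let $R\subset W$ be the set reachable from $x$, including $x$. These arcs project to arcs between bins, so no member of $R$ is underfull. Hence
$$\sum_{\gamma\in R} w(\gamma)<\sum_{\gamma\in R}q(\gamma).$$

Now count the pairs $(\gamma,\zeta)$ where $\gamma\in R$ and $\zeta\in Y_j[x]$ is adjacent both to $\gamma$ and to another member of $W$. There are at least $2\sum_Rq$ such pairs, and each such $\zeta$ lies in $Y_{j-1}[x]$.

If $\zeta$ rejects $\gamma$, choose another neighbour $\gamma'\in W$ of $\zeta$. Then $\gamma'\in R$, and $(\gamma',\zeta)$ is an unrejected pair. Since $\zeta$ rejects only one neighbour, this maps rejected pairs injectively to unrejected pairs. So the number of pairs is at most $2\sum_Rw$. This contradiction proves the claim.

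Let $E_{j-1}$ consist of the arrows of $E_j$ with source outside $S_j$, together with the unrejected arrows from $S_j$ into $Y_{j-1}$. Then $\deg_{j-1}\ge c\deg_j$, and every point of $Y_{j-1}$ has lost an arrow. This completes the construction.

**Step 3: the operator.** The line bundle is trivial on the pieces of a finite clopen partition of $E_1$. So there is $T\in A_Z$, supported on $E_1$, with $|T(e)|=\deg_1(s(e))^{-1/2}$ for $e\in E_1$. On $\ell^2(V[x])$, the operator $\lambda_x(T^*T)$ has propagation in $K$, diagonal entries $1$, and all entries bounded by $1$.

Let $\xi$ be a unit vector supported on $W\subset V[x]$ with $|W|\le N$. Put $a_\gamma=|\xi(\gamma)|\deg_1(\gamma)^{-1/2}$. The off-diagonal terms of $\|\lambda_x(T)\xi\|^2$ come from common $E_1$-neighbours. Neighbours in $Y_1[x]$ contribute nothing. We estimate the contribution of the layer $(Y_j\setminus Y_{j-1})[x]$, for $2\le j\le m$.

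Let $W_j$ be the set of members of $W$ with an $E_1$-neighbour in this layer. No member of $W_j$ lies in $S_i[x]$ for any $2\le i\le j$, since all arrows of $E_1$ from $S_i$ end in $Y_{i-1}\subset Y_{j-1}$. Hence $\deg_1=\deg_j$ on $W_j$, and no subset of $W_j$ is $j$-dense.

By repeatedly removing a vertex that violates density, we can order $W_j$ so that each $\gamma$ shares fewer than $2q(\gamma)\le4c\deg_1(\gamma)$ neighbours in the layer with later vertices. Put $\theta=2\sqrt c$. Summing over $\zeta$ in the layer and over its neighbours $\gamma<\gamma'$ in $W_j$, we get
$$\sum_\zeta\sum_{\gamma<\gamma'}2a_\gamma a_{\gamma'}\le\sum_\zeta\sum_{\gamma<\gamma'}\big(\theta^{-1}a_\gamma^2+\theta a_{\gamma'}^2\big)\le 4cm\theta^{-1}+m\theta=\frac1{2m}.$$

There are fewer than $m$ layers, so $\|\lambda_x(T)\xi\|^2\ge1/2$. Lemma 2.1 gives $T^*T\ge\frac141_V$. Since $T=1_UT$, we obtain $1_V\precsim1_U$. ∎

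## 5. Comparison of sets and the dichotomy

For bounded continuous $f,g:Z\to\mathbb Z_{\ge0}$, write $f\preceq g$ if there are finitely many tame bisections $B_i$ with
$$f=\sum1_{s(B_i)},\qquad\sum1_{r(B_i)}\le g .$$
This relation is additive. It is transitive, as one sees by cutting bisections into clopen pieces. By minimality and compactness, if a clopen $U\subset Z$ contains the trace of a nonempty open subset of $X$, then $1\preceq m1_U$ for some $m$. We call such a set $U$ *full*.

A *mean* is a finitely additive probability $\nu$ on the clopen subsets of $Z$ with $\nu(s(B))=\nu(r(B))$ for all tame bisections $B$. It integrates functions in $C_b(Z)$, and the restriction of this integral to $C(X)$ is given by a measure in $M$.

The reduction to a small remainder in the next proof follows the strategy of [GL].

**Lemma 5.1.** *Let $V,U,U'\subset Z$ be clopen, with $U,U'$ full and disjoint. If $\nu(V)<\nu(U)$ for all means $\nu$, then $1_V\precsim1_U+1_{U'}$ in $A_Z$.*

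*Proof.* We first show that $l1_V\preceq l1_U$ for some $l\ge1$, by the usual Tarski argument. Work with finitely valued continuous rational functions on $Z$. Let $\mathcal C$ be the rational cone generated by the nonnegative functions and the functions $1_{r(B)}-1_{s(B)}$. Put
$$p(f)=\inf\{t\in\mathbb Q:t-f\in\mathcal C\}.$$
If $p(1_V-1_U)\ge0$, then $p$ is finite and sublinear, and Hahn–Banach gives a mean with $\nu(V)\ge\nu(U)$. Hence $p(1_V-1_U)<0$.

Clearing denominators gives $k\ge1$ and $h\ge0$ with $k1_V+1+h\preceq k1_U+h$. Choose $j\geq 1$ with $h\preceq j1_U$, and iterate the inequality $j$ times. This gives $(jk+j)1_V\preceq(jk+j)1_U$. Put $l=jk+j$.

Let $E$ be the union of the bisections witnessing $l1_V\preceq l1_U$. For clopen $C\subset V$, restriction gives
$$l1_C\preceq l1_{r(EC)}.\tag{5.1}$$
Choose $m$ with $l\cdot 1\preceq m1_{U'}$, and put $L=m\,d(m)$. Apply Lemma 4.1 to $E$ and $L$, with all capacities equal to $1$.

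From each occupied bin select one chosen arrow, using a fixed ordering of bisections. Let $V_1$ be the set of sources of the selected arrows, and let $V_2=V\setminus V_1$. The selected arrows form a tame bisection, so $1_{V_1}\precsim1_U$.

Let $Q_i$ be the set of bins reachable from an overfull bin in at most $i$ steps. For $i\le L$, all of them are occupied. So $\pi^{-1}(Q_i)$ is the disjoint union of $V_2$ and a set carried onto $Q_i$ by the selected arrows. Its neighbours lie in $Q_{i+1}$. By (5.1),
$$l1_{Q_i}+l1_{V_2}\preceq l1_{Q_{i+1}}\qquad(i<L).$$
Induction gives $L1_{V_2}\preceq l\cdot1\preceq m1_{U'}$.

Take bisections witnessing $L1_{V_2}\preceq m1_{U'}$. Each arrow belongs to at most $m$ of them. In their union, each point of $V_2$ therefore emits at least $d(m)$ arrows, and each point of $U'$ receives at most $m$. Proposition 4.2 gives $1_{V_2}\precsim1_{U'}$. ∎

**Proof of part 1 of the Main Theorem.** The function $\mu(U)-\mu(F)$ is lower semicontinuous, so it is bounded away from zero on $M$. We may therefore remove a small closed ball from $U$ without losing the hypothesis. The interior of the ball contains any finite number of disjoint nonempty open sets.

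We first show that, for each $Z$ from Lemma 2.2,
$$g_O\precsim g_U\quad\text{for some open }O\supset F\cap Z.\tag{5.2}$$
This is trivial if $Z$ is empty. Otherwise choose disjoint nonempty open $W,W'\subset U$ with $\mu(F)<\mu(W)$ for all $\mu$. Dini's argument gives $f,g\in C(X,[0,1])$ such that $f=1$ near $F$, $0\ne g\in C_c(W)$, and $\mu(f)<\mu(g)$ for all $\mu$.

Choose a clopen $V$ with $F\cap Z\subset V\subset\{f=1\}$. Choose full clopen sets $C,C'$ whose closures in $X$ lie in $W,W'$ respectively, with $C\supset Z\cap\operatorname{supp}g$. Every mean satisfies $\nu(V)\le\nu(f)<\nu(g)\le\nu(C)$. By Lemma 5.1, $1_V\precsim1_C+1_{C'}\precsim g_U$ in $A_Z$. Lemma 3.1(a) gives (5.2).

Now choose disjoint nonempty open $U_0,\dots,U_n\subset U$ with $\mu(F)<\mu(U_0)$ for all $\mu$. By (5.2) there is an open $O_0\supset F\cap Z_0$ with $g_{O_0}\precsim g_{U_0}$. The compact set $F'=F\setminus O_0$ misses $Z_0$, so it is null for all $\mu$. For $i\ge1$, (5.2) then gives an open $O_i\supset F'\cap Z_i$ with $g_{O_i}\precsim g_{U_i}$. The set $O=\bigcup O_i$ contains $F$, and $g_O\precsim\bigoplus g_{U_i}\precsim g_U$. ∎

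**Proof of part 2.** Let $0\ne b\in A_+$. Choose $x$ with trivial isotropy and $\mathbb E(b)(x)=4c>0$. Choose a self-adjoint $b'\in C_c(G,\Sigma)$ within $c$ of $b$.

There is an open $U\ni x$ on which $\mathbb E(b)>3c$, such that no non-unit arrow in $\operatorname{supp}b'$ has both ends in $U$. Then $g_Ubg_U\ge cg_U^2$, so $g_U\precsim b$. Together with minimality, this shows that $A$ is simple.

If $M=\emptyset$, part 1 with $F=X$ gives $1\precsim g_U\precsim b$. So $A$ is purely infinite. If $\mu\in M$, then $\tau_\mu$ is a faithful trace, and $A$ is stably finite. ∎

## 6. Continuous restricted invertibility

For the rest of the paper, $G$ is essentially free and $M\ne\emptyset$. Since invariant measures have full support, $G$ is topologically principal and $A$ is simple. Fix $Z$ from Lemma 2.2.

We first need a local form of the method of conditional expectations. Similar rounding is used in distributed computing [FGGKR]. Its advantage here is that one rounding serves all measures.

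**Lemma 6.1.** *Let $a\in C_b(Z)$ be real. Let $\beta$ be a bounded continuous real function on $G_Z\setminus Z$ such that $\sup_{x\in Z}\sum_{\gamma\in G_x\setminus K}|\beta(\gamma)|$ tends to $0$ as the compact set $K\supset X$ increases to $G$. For continuous $\sigma:Z\to[0,1]$ put*
$$J_\mu(\sigma)=\int_Z\sigma(x)\Big(a(x)+\sum_{\gamma\in G_x\setminus\{x\}}\beta(\gamma)\sigma(r(\gamma))\Big)d\mu(x).$$
*For every such $\sigma$ and every $\varepsilon>0$ there is a clopen $S$ with $J_\mu(1_S)\le J_\mu(\sigma)+\varepsilon$ for all $\mu\in M$.*

*Proof.* Up to a uniformly small error, we may restrict $\beta$ to a tame set. By invariance of $\mu$, we may then assume $\beta(\gamma)=\beta(\gamma^{-1})$. Let $K\subset G\setminus X$ be a compact set outside which $\beta$ vanishes.

The set of points fixed by an arrow of $K$ is compact and null for all $\mu$. Every other point has a neighbourhood that does not contain both ends of any arrow of $K$. So there is a clopen partition $Z=C_0\sqcup\dots\sqcup C_k$ such that $C_0$ has uniformly small measure, and no arrow of $K$ has both ends in the same $C_j$ with $j\ge1$.

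Set $\sigma=0$ on $C_0$. This changes $J_\mu$ by a uniformly small amount.

Treat $C_1,\dots,C_k$ in turn. Changing the current function $\sigma$ to $\sigma'$ on $C_j$ changes $J_\mu$ by $\int_{C_j}(\sigma'-\sigma)u\,d\mu$, where
$$u(x)=a(x)+2\sum_{\gamma\in G_x\setminus\{x\}}\beta(\gamma)\sigma(r(\gamma)).$$
The function $u$ is continuous and independent of $\mu$. On $C_j$, let $\sigma'$ be the indicator of a clopen set between $\{u\le-\varepsilon/2\}$ and $\{u<0\}$. Then $(\sigma'-\sigma)u\le\varepsilon/2$. These changes together cost at most $\varepsilon/2$. ∎

The next proof adapts the barrier method of Batson, Spielman and Srivastava [BSS, SS]. We lower the spectrum at unit speed while deleting each point at a rate equal to the diagonal entry of the inverse. A correction of very small trace keeps the operator invertible. Property A lets us discard that correction at the end.

**Proposition 6.2.** *Let $e\in A_+$ and $\alpha,\eta>0$. There are a clopen $V\subset Z$ and $c>0$ such that*
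$$1_Ve1_V\ge\tfrac c41_V,\qquad \mu(V)\ge\tau_\mu\big(e(e+\alpha)^{-1}\big)-\eta\quad\text{for all }\mu\in M .$$

*Proof.* Assume $\eta\le1$. Choose constants in the following order.

* Put $c=\alpha\eta/8$.
* Take $N$ from localization for the family $\lambda_x(e)$, with error $c/4$.
* Choose $0<\kappa\le\alpha$ with $8N(\alpha+c)\kappa/c^2\le\eta/4$. Put $C=1+3(\alpha+2c)\kappa^{-3}$.
* Choose an integer $L$ so large that $\delta=(\alpha+c)/L$ satisfies $\delta\le\kappa/2$ and $LC\delta^2\le\eta/4$.

Put $w_i=\alpha+2c-i\delta$, so that $w_i\ge c$ for $0\le i\le L$.

We construct decreasing clopen sets $V_i$ and elements $B_i\ge\kappa1_{V_i}$ of $1_{V_i}A_Z1_{V_i}$. We start with $V_0=Z$ and $B_0=e+\alpha$. Let $R_i$ be the inverse of $B_i$ in its corner, and put
$$\Psi_i(\mu)=\mu(Z\setminus V_i)+w_i\tau_\mu(R_i).$$
We will arrange that
$$\Psi_{i+1}(\mu)\le\Psi_i(\mu)+C\delta^2\qquad\text{for all }\mu\in M.\tag{6.1}$$

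**Deleting points.** Write $R=R_i$, $w=w_{i+1}$ and $\tau=\tau_\mu$. Put $\rho=\mathbb E(R)$ and $\rho_2=\mathbb E(R^2)$. On $V_i$, the function $\rho$ is bounded away from zero and is at most $1/\kappa$.

For clopen $S\subset V_i$, let $B'$ be the compression of $B_i$ to $V_i\setminus S$, and let $R'$ be its inverse. Put $Y=1_SR1_S$ and $D=1_S/\rho$. The Schur complement formula gives $R'=R-RY^{-1}R$, where $Y^{-1}$ is taken in the corner of $1_S$. In particular $0\le R'\le R$.

Expanding $(Y^{-1}-D)Y(Y^{-1}-D)\ge0$ gives $Y^{-1}\ge2D-DRD$. Hence
$$\tau(R')\le\tau(R)-2\tau(DR^2)+\tau(DRDR^2).$$
Both $\tau(DR^2)$ and the contribution of the units to $\tau(DRDR^2)$ equal $\int_S\rho_2/\rho\,d\mu$. Therefore
$$\mu(S)+w\tau(R')\le w\tau(R)+J_\mu(1_S),$$
where $J_\mu$ is defined by
$$a=1-\frac{w\rho_2}{\rho},\qquad\beta(\gamma)=\frac{w\operatorname{Re}\big(R(\gamma^{-1})\,R^2(\gamma)\big)}{\rho(s(\gamma))\,\rho(r(\gamma))}.$$
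Here $a$ is set to zero outside $V_i$, and $\beta$ is zero unless both ends of $\gamma$ lie in $V_i$. The summability hypothesis of Lemma 6.1 follows from Cauchy–Schwarz, since $R$ is a norm limit of sections that vanish outside compact sets.

The function $\delta\rho$ takes values in $[0,1]$, and
$$J_\mu(\delta\rho)=\delta\tau(R)-w\delta\tau(R^2)+w\delta^2\Big(\tau(R^3)-\int\rho\rho_2\,d\mu\Big).$$
Apply Lemma 6.1 with error $\delta^2$, and intersect the resulting set with $V_i$. We obtain one clopen $S\subset V_i$ such that, for all $\mu$,
$$\mu(S)+w\tau(R')\le(w+\delta)\tau(R)-w\delta\tau(R^2)+(1+w\kappa^{-3})\delta^2.\tag{6.2}$$

**Lowering the spectrum.** Put $V_{i+1}=V_i\setminus S$ and
$$B_{i+1}=B'-\delta1_{V_{i+1}}+\delta\kappa R'.$$
The function $t\mapsto t-\delta+\delta\kappa/t$ is increasing on $[\kappa,\infty)$ and fixes $\kappa$. So $B_{i+1}\ge\kappa1_{V_{i+1}}$. Functional calculus also gives
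$$R_{i+1}\le(B'-\delta)^{-1}\le R'+\delta R'^2+2\delta^2\kappa^{-3}.$$
Since $0\le R'\le R$, we have $\tau(R'^2)\le\tau(R^2)$. Combining these inequalities with (6.2) and $w+\delta=w_i$ proves (6.1).

**Discarding the correction.** By (6.1), for all $i\le L$,
$$\Psi_i(\mu)\le\tau_\mu\big(\alpha(e+\alpha)^{-1}\big)+\eta/2\le2.\tag{6.3}$$
In particular $\tau_\mu(R_i)\le2/c$. Let $k\ge0$ be the sum of the $L$ corrections $\delta\kappa R'$. Then
$$1_{V_L}(e-c+k)1_{V_L}=B_L\ge0,\qquad\tau_\mu(k)\le2(\alpha+c)\kappa/c .$$

Choose a clopen $V\subset V_L$ such that $\mathbb E(k)<c/(2N)$ on $V$ and $\mathbb E(k)>c/(4N)$ on $V_L\setminus V$. By the choice of $\kappa$,
$$\mu(V_L\setminus V)\le4N\tau_\mu(k)/c\le\eta/4 .$$
Together with (6.3), this gives the required bound on $\mu(V)$.

Let $W\subset V[x]$ with $|W|\le N$. The positive matrix $\lambda_x(k)_W$ has trace at most $c/2$, and hence norm at most $c/2$. So $\lambda_x(e)_W\ge c/2$. Localization gives $1_Ve1_V\ge\frac c41_V$. ∎

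## 7. Proof of part 3

The product of $G$ with a finite pair groupoid satisfies the same hypotheses, and its algebra is a matrix algebra over $A$. So the statements below about elements of $A$ also apply to matrices.

**Strict comparison.** Let $a,b\in A_+$ satisfy $d_\mu(a)<d_\mu(b)$ for all $\mu$. Fix $\varepsilon>0$ and put
$$e=(1-a/\varepsilon)_+,\qquad \psi=\min(1,2a/\varepsilon).$$
We have $\tau_\mu(\psi)\le d_\mu(a)$. Also $\tau_\mu(b(b+\alpha)^{-1})$ increases to $d_\mu(b)$ as $\alpha\downarrow0$. Dini's argument gives $\alpha,\eta>0$ with
$$\tau_\mu(\psi)+2\alpha+2\eta<\tau_\mu\big(b(b+\alpha)^{-1}\big)\qquad\text{for all }\mu .$$

Apply Proposition 6.2 and Lemma 3.1(b) to $e$ and to $b$, obtaining open sets $O_e$ and $O_b$. Then $g_{O_b}\precsim b$. Since $\alpha(e+\alpha)^{-1}\le\psi+2\alpha$,
$$\mu(X\setminus O_e)\le\tau_\mu(\psi)+2\alpha+\eta<\mu(O_b).$$
By part 1 there is an open $O\supset X\setminus O_e$ with $g_O\precsim b$.

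Choose $0\le f\le1$ with $f\in C_c(O_e)$ and $1-f\in C_c(O)$. For some $c'>0$,
$$c'f^2\le fef\le2e+2(1-f)^2 .$$
As $f^2+(1-f)^2\ge 1/2$, the element $e+(1-f)^2$ is invertible. The element $a'=(a-\varepsilon)_+$ satisfies $a'e=0$. Hence
$$a'\precsim a'\big(e+(1-f)^2\big)a'=a'(1-f)^2a'\precsim1-f\precsim b .$$
Since $\varepsilon$ was arbitrary, $a\precsim b$. Strict comparison implies that $\mathrm{Cu}(A)$ is almost unperforated.

**Almost divisibility.** Let $0\ne a\in A_+$, $\varepsilon>0$ and $0<\theta'<\theta''<1$. We claim that some $g\in C(X)_+$ satisfies
$$\theta'd_\mu((a-\varepsilon)_+)<d_\mu(g)<\theta''d_\mu(a)\qquad\text{for all }\mu.\tag{7.1}$$

Fix $\theta\in(\theta',\theta'')$ and $\alpha>0$ with $\theta'(1+\alpha/\varepsilon)<\theta$. The function $u(\mu)=\tau_\mu(a(a+\alpha)^{-1})$ is bounded away from zero, and $d_\mu((a-\varepsilon)_+)\le(1+\alpha/\varepsilon)u(\mu)$. For any $\eta>0$, Proposition 6.2 gives a clopen $V$ with $1_V\precsim a$ in $A_Z$ and
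$$u(\mu)-\eta\le\mu(V)\le d_\mu(a).$$

Take a nonempty open $W$ with $\sup_\mu\mu(W)\le\eta$. By minimality, $V$ is partitioned by the sources of finitely many tame bisections $B_i$ with ranges in $W$. Put $h=\sum1_{r(B_i)}$. Over each point $y$, keep the first $\lfloor\theta h(y)\rfloor$ incoming arrows. Let $V'$ be the clopen set of their sources. Then
$$\theta\mu(V)-\eta\le\mu(V')\le\theta\mu(V).$$
Write $V'=O\cap Z$ with $O$ open. For small $\eta$, the function $g=g_O$ satisfies (7.1).

Now let $0\ne x\in\mathrm{Cu}(A)$ and $k\ge1$. Write $x=\sup x_i$, where $x_i\ll x_{i+1}$ are classes of nonzero positive matrices. Choose a strictly increasing sequence $\theta_i$ in $(\frac1{k+1},\frac1k)$. By (7.1) there are classes $y_i$ with
$$\theta_id_\mu(x_i)<d_\mu(y_i)<\theta_{i+1}d_\mu(x_{i+1})\qquad\text{for all }\mu .$$
Strict comparison gives $y_i\le y_{i+1}$, $ky_i\le x_{i+1}$ and $x_i\le(k+1)y_i$. So $y=\sup y_i$ satisfies $ky\le x\le(k+1)y$.

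**Stable rank.** Lin [Li] proved that a $\sigma$-unital finite simple $C^*$-algebra whose Cuntz semigroup is almost unperforated and almost divisible has stable rank one. This applies to $A$.

**Real rank.** Suppose $\dim X=0$. Then $Z=X$ and $A_Z=A$. We show that for $a\in A_+$ and $\varepsilon>0$ there is a projection $p$ with $(a-\varepsilon)_+\precsim p\precsim a$.

If the spectrum of $a$ misses $(0,\varepsilon)$, take the support projection of $a$. Otherwise put $\psi=\min(1,a/\varepsilon)$. Since $\tau_\mu$ is faithful,
$$d_\mu((a-\varepsilon)_+)\le\tau_\mu(\psi)<d_\mu(a)\qquad\text{for all }\mu .$$
Dini's argument and Proposition 6.2 give a clopen $V$ with $1_V\precsim a$ and $\mu(V)>\tau_\mu(\psi)$ for all $\mu$. By strict comparison, $p=1_V$ works.

It follows that every element of $\mathrm{Cu}(A)$ is the supremum of an increasing sequence of classes of projections. For algebras of stable rank one, this is equivalent to real rank zero [CEI]. This completes the proof of the Main Theorem. ∎

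## References

[BL] S. Barlak, X. Li, *Cartan subalgebras and the UCT problem*, Adv. Math. 316 (2017).

[BSS] J. Batson, D. Spielman, N. Srivastava, *Twice-Ramanujan sparsifiers*, SIAM J. Comput. 41 (2012).

[Be] J. Bell, *Selfless nonnuclear crossed products*, arXiv:2609.34011.

[BGK] J. Bell, S. Geffen, D. Kerr, *Stable rank one in nonnuclear crossed products*, preprint.

[BP] P. Boldrini, A. Prasad, *Topologically free minimal actions without dynamical comparison*, arXiv:2607.01896.

[CTWY] X. Chen, R. Tessera, X. Wang, G. Yu, *Metric sparsification and operator norm localization*, Adv. Math. 218 (2008).

[CEI] K. Coward, G. Elliott, C. Ivanescu, *The Cuntz semigroup as an invariant for $C^*$-algebras*, J. Reine Angew. Math. 623 (2008).

[EL] G. Elek, G. Lippner, *Borel oracles. An analytical approach to constant-time algorithms*, Proc. Amer. Math. Soc. 138 (2010).

[ET] G. Elek, Á. Timár, *The almost finite–purely infinite dichotomy for minimal amenable ample groupoids*, arXiv:2610.06713.

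[FGGKR] S. Faour, M. Ghaffari, C. Grunau, F. Kuhn, V. Rozhoň, *Local distributed rounding: generalized to MIS, matching, set cover, and beyond*, SODA 2023.

[GGKN] E. Gardella, S. Geffen, J. Kranz, P. Naryshkin, *Classifiability of crossed products by nonamenable groups*, J. Reine Angew. Math. 797 (2023).

[GK] J. Giol, D. Kerr, *Subshifts and perforation*, J. Reine Angew. Math. 639 (2010).

[GL] E. Glasner, C. Liu, *Comparison and almost finiteness for actions of amenable groups*, arXiv:2609.23702.

[HW] W. Hurewicz, H. Wallman, *Dimension Theory*, Princeton University Press, 1941.

[KM] D. Keuppens, D. Martínez, *A groupoid model for Rørdam's finite-infinite $C^*$-algebra*, arXiv:2610.01543.

[KMP] B. Kwaśniewski, R. Meyer, A. Prasad, *Type semigroups for twisted groupoids and a dichotomy for groupoid $C^*$-algebras*, arXiv:2502.17190.

[Li] H. Lin, *Strict comparison and stable rank one*, J. Funct. Anal. (2025).

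[LMW] C. Liu, X. Ma, J. Wu, *Groupoid strict comparison for ample groupoids: fiberwise supramenability and topological amenability*, arXiv:2610.08511.

[Mat] K. Matsumoto, *Actions of symbolic dynamical systems on $C^*$-algebras II. Simplicity of $C^*$-symbolic crossed products and some examples*, arXiv preprint, 2007.

[Oz] N. Ozawa, *Amenable actions and exactness for discrete groups*, C. R. Acad. Sci. Paris 330 (2000).

[Re] J. Renault, *Cartan subalgebras in $C^*$-algebras*, Irish Math. Soc. Bull. 61 (2008).

[Rø] M. Rørdam, *A simple $C^*$-algebra with a finite and an infinite projection*, Acta Math. 191 (2003).

[RS] M. Rørdam, A. Sierakowski, *Purely infinite $C^*$-algebras arising from crossed products*, Ergodic Theory Dynam. Systems 32 (2012).

[STW] C. Schafhauser, A. Tikuisis, S. White, *Nuclear $C^*$-algebras: 99 problems*, arXiv:2506.10902.

[SS] D. Spielman, N. Srivastava, *An elementary proof of the restricted invertibility theorem*, Israel J. Math. 190 (2012).

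[Sz] G. Szabó, *The Rokhlin dimension of topological $\mathbb Z^m$-actions*, Proc. Lond. Math. Soc. 110 (2015).

[Ta] T. Takeishi, *On nuclearity of $C^*$-algebras of Fell bundles over étale groupoids*, Publ. Res. Inst. Math. Sci. 50 (2014).
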